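# Perpetual adiabaticity of the driven anharmonic oscillator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exact quantum dynamics of a quartic oscillator under a slowly varying force of arbitrary strength. After a linear ramp of duration $\Delta$ the excitation amplitude is $O(1/\Delta)$, uniformly in the level. Our main result concerns forces that act forever. For an analytic force with finitely or infinitely many nonresonant frequencies, varying at rate $\epsilon$, we construct an exact Liouville–von Neumann invariant that stays within $O(\epsilon)$ of the instantaneous number operator, in operator norm and for all time. This holds for all small rates outside an exponentially small set. Some exceptional set is unavoidable: for a generic periodic force, adiabaticity is broken by a fixed amount at arbitrarily small rates.

**Keywords:** anharmonic oscillator, driven, adiabatic invariant, Liouville–von Neumann approach, KAM theory

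## 1. Introduction

Time-dependent oscillators are basic models of quantum systems out of equilibrium. For a harmonic oscillator, the dynamics is solved by invariant operators that satisfy the Liouville–von Neumann (LvN) equation [1]. Kim and Yee [2] applied this method, in a Gaussian approximation, to the driven anharmonic oscillator
$$
H(F)=\frac{p^2}{2}+\frac{\omega^2q^2}{2}+\frac{\lambda q^4}{4!}-Fq ,\qquad \hbar=m=1. \tag{1}
$$
For a linearly rising force they found a residual oscillation, of first order in $\lambda$, that survives an infinitely slow ramp. They concluded that adiabaticity is minimally broken.

For the exact dynamics, the adiabatic theorem [3] excludes such a residue after a single ramp. It does not decide what happens when a force $F(\epsilon t)$ keeps acting, because its error bound grows with time. Analyticity extends adiabatic estimates to times of order $e^{c/\epsilon}$ [4]. For spectra with widening gaps, the energy can be bounded by small powers of $t$ or by powers of $\log t$ [5]. Neither result gives control that is uniform in time.

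Uniform control has come from Kolmogorov–Arnold–Moser (KAM) theory. Quasi-periodically forced anharmonic oscillators were reduced to constant coefficients in [6], and the forced quartic oscillator itself in [7, 8]. Infinitely many frequencies were treated on the circle in [9]. All these works require a small perturbation, while [10] treats fast driving of a wave equation.

An adiabatic force is neither small nor fast. Its amplitude is fixed and its frequencies tend to zero. Studies of few-level systems show that high-order resonances can then spoil adiabatic following [11, 12]. The "eternal adiabaticity" of [13] concerns time-independent generators. In classical mechanics Arnold proved that the action of a nonlinear oscillator under slow periodic driving is a *perpetual* adiabatic invariant [14]. We know of no corresponding theorem for the quantum oscillator.

In this paper we prove one. Let $N(t)$ be the operator that equals $n$ on the $n$th instantaneous level, and let $U(t,s)$ be the propagator. For periodic, quasi-periodic and almost periodic forces of any amplitude we show that
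$$
\sup_{t,s\in\mathbb R}\big\|U(t,s)^\dagger N(t)\,U(t,s)-N(s)\big\|\le C\epsilon , \tag{2}
$$
except on a set of rates of exponentially small measure. The coupling $\lambda>0$ is arbitrary, and $\omega^2$ may have either sign.

We follow the strategy of Arnold and Neishtadt [14, 15]: exponentially accurate averaging, then a KAM iteration. The iteration is of the usual reducibility type [6, 16], with weights for infinitely many angles as in [9]. Two obstacles are specific to (1). The perturbation $Fq$ is as large as the level spacing at every energy. Also, the dynamical phases are of size $1/\epsilon$ and must be controlled at complex angles for all levels at once.

Sec. 2 sets up the instantaneous basis, and Sec. 3 treats the linear ramp. The main result is proved in Sec. 4. In Sec. 5 we show that exceptional rates occur, and Sec. 6 discusses the results. The spectral estimates and the KAM iteration are given in two appendices.

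## 2. The driven oscillator in the instantaneous basis

Let $|F|\le f_0$, with $f_0$ arbitrary. The operator (1) has simple eigenvalues $E_0(F)<E_1(F)<\cdots$ and real normalized eigenfunctions $\varphi_n(F)$. Put
$$
w_n=(n+1)^{1/3},\qquad X_{mn}=\langle\varphi_m,q\varphi_n\rangle,\qquad D=\mathrm{diag}(E_n),\qquad N=\mathrm{diag}(n).
$$
The positive constants $c,C$ may depend on $\omega,\lambda,f_0$ and, in Sec. 4, on the force. They never depend on the level, the time or the rate.

We use one known spectral fact. At $F=0$, the Bohr–Sommerfeld rule $\oint p\,dq=2\pi(n+\frac12)+o(1)$ holds as $n\to\infty$ [17]. Thus $E_n(0)\asymp w_n^4$ and $E_{n+1}(0)-E_n(0)\asymp w_n$ for large $n$. From this, Appendix A derives
$$
|E_m-E_n|\ge c\,|m-n|\,w_{\max(m,n)}, \tag{3}
$$
$$
|X_{mn}|\le C_j\,w_{\min(m,n)}\,(1+|m-n|)^{-j}\qquad\text{for every } j, \tag{4}
$$
$$
|E_n(F)-E_n(0)|\le C/w_n . \tag{5}
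$$
By (4), $q(N+1)^{-1}$ is bounded.

Expand the state as $\psi(t)=\sum_n u_n(t)\varphi_n(F(t))$. The Schrödinger equation becomes
$$
i\dot u=(D-i\dot FK)u,\qquad K_{mn}=\frac{X_{mn}}{E_m-E_n}\ \ (m\ne n),\qquad K_{nn}=0. \tag{6}
$$
We measure matrices by the norm
$$
[\![A]\!]=\sum_{j\in\mathbb Z}(1+|j|)^2\sup_{m-n=j}|A_{mn}| .
$$
This norm is submultiplicative and increases with the moduli of the entries. It dominates the operator norms $\|A\|$ and $\|[N,A]\|$. A matrix of finite norm preserves the domain of $N^s$ for $0\le s\le2$, and hence the domain of $D$.

**Lemma 1.** *The functions $E_n(F)$ and $K(F)$ extend holomorphically to a complex neighbourhood of $[-f_0,f_0]$ that does not depend on $n$. There (3) holds, $[\![K]\!]\le C$, and $|E_n(F)-E_n(0)|\le Cw_n$.*

The proof is in Appendix A.

We shall repeatedly use one change of variables. Let the generator of the evolution be $G+R$, with $G$ real diagonal and $R$ Hermitian. Substitute $u=e^{Y}u'$ with $Y$ anti-Hermitian, and put $S=[G,Y]-i\dot Y$. The new generator is
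$$
G+R+S+Q,\qquad Q=e^{-Y}Re^{Y}-R+\int_0^1\big(e^{-sY}Se^{sY}-S\big)\,ds . \tag{7}
$$
In any submultiplicative norm in which $Y$ has size at most one,
$$
[\![Q]\!]\le C\,[\![Y]\!]\,\big([\![R]\!]+[\![S]\!]\big). \tag{8}
$$

## 3. Oscillator with a linear ramp

We first take the force of [2], namely $F=ft/\Delta$ for $0\le t\le\Delta$, with $F$ constant before and after. Apply (7) with $G=D$, $R=-i(f/\Delta)K$ and
$$
Y_{mn}=\frac{if}{\Delta}\,\frac{X_{mn}}{(E_m-E_n)^2}\quad(m\neq n),\qquad Y_{nn}=0.
$$
Then $[D,Y]=-R$. By Lemma 1 and Cauchy's estimate, the new perturbation $-i\dot Y+Q$ is $O(\Delta^{-2})$ in the norm $[\![\cdot]\!]$.

A second step, with $Y=O(\Delta^{-2})$, removes its off-diagonal part and leaves a remainder $O(\Delta^{-3})$. Over the time $\Delta$, the diagonal part changes the phases by $O(\Delta^{-1})$ and the remainder contributes $O(\Delta^{-2})$. With $\Phi_n=\int_0^\Delta E_n\,dt$, we obtain for $m\ne n$
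$$
\langle\varphi_m(f),U(\Delta,0)\varphi_n(0)\rangle
=Y_{mn}(f)\,e^{-i\Phi_n}-Y_{mn}(0)\,e^{-i\Phi_m}+O(\Delta^{-2}). \tag{9}
$$
The error is bounded in $[\![\cdot]\!]$, so
$$
\|U(\Delta,0)^\dagger N(\Delta)U(\Delta,0)-N(0)\|\le C/\Delta .
$$

In particular, an initial ground state satisfies $\langle q\rangle=X_{00}(f)+O(1/\Delta)$ for all $t\ge\Delta$. The $\Delta$-independent oscillation found in [2] is therefore absent from the exact evolution. Equation (9) is standard adiabatic perturbation theory, and we have added only the uniformity in the level.

We also record a consequence of the first step alone. For an analytic force $F(\epsilon t)$ of period $T=2\pi/\epsilon$, that step leaves a perturbation $O(\epsilon^2)$. Hence, with a bar denoting the mean over the angle,
$$
U(T,0)\varphi_n=e^{-2\pi i\bar E_n/\epsilon}\varphi_n+O(\epsilon). \tag{10}
$$

## 4. Almost periodic force and the infinite time limit

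Let $\theta=(\theta_1,\theta_2,\dots)$ consist of $d$ angles, where $1\le d\le\infty$. For an integer vector $k$ with finitely many nonzero entries, put $|k|=\sum_j j|k_j|$. We consider the real force $F(\epsilon\alpha t)$, where
$$
F(\theta)=\sum_kF_ke^{ik\cdot\theta},\qquad \sum_k|F_k|e^{\sigma_F|k|}<\infty\quad\text{for some }\sigma_F>0 . \tag{11}
$$
The frequencies $\alpha_j$ are bounded, and for some $\kappa>0$ and $\frac12<a<1$ they satisfy
$$
|\alpha\cdot k|\ge\kappa\,e^{-|k|^a}\qquad(k\ne0). \tag{12}
$$

By the usual bound on integer partitions, at most $e^{C\sqrt n}$ vectors have $|k|=n$. Thus $\sum_ke^{-|k|^a}<\infty$, and (12) holds for almost every $\alpha\in[1,2]^d$. It also holds for every Diophantine vector when $d$ is finite, and for every periodic force.

**Theorem 1.** *Assume (11) and (12). There are $\epsilon_0,c,C>0$ and a set $\mathcal B\subset(0,\epsilon_0)$ with*
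$$
\mathrm{meas}\big(\mathcal B\cap(0,\epsilon)\big)\le Ce^{-c/\epsilon}\qquad(0<\epsilon\le\epsilon_0)
$$
*such that the following holds for every $\epsilon\in(0,\epsilon_0)\setminus\mathcal B$. In the instantaneous basis,*
$$
U(t,s)=V(\epsilon\alpha t)\,e^{-i\Lambda(t-s)}\,V(\epsilon\alpha s)^\dagger\qquad(t,s\in\mathbb R). \tag{13}
$$
*Here $\Lambda$ is real, diagonal and constant, and $V(\theta)$ is unitary, continuous in $\theta$, and satisfies $\|[N,V(\theta)]\|\le C\epsilon$. In particular, (2) holds.*

We prove this on an interval $\epsilon\in[\epsilon_*,2\epsilon_*]$, with $\epsilon_*$ small. For matrices that depend on $\theta$ and $\epsilon$, we use the submultiplicative norms
$$
[\![A]\!]_s=\sum_ke^{s|k|}\Big(\sup_\epsilon[\![A_k]\!]+\epsilon_*\,\mathrm{Lip}_\epsilon A_k\Big),
$$
where the Lipschitz constant is also measured in $[\![\cdot]\!]$. Time derivatives are $\epsilon\partial$, where $\partial=\alpha\cdot\partial_\theta$, and
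$$
[\![\epsilon\partial A]\!]_{s-\delta}\le C\epsilon_*\delta^{-1}[\![A]\!]_s .
$$

Let $\mathbb T_s=\{\theta:|\mathrm{Im}\,\theta_j|\le js\}$. If a continuous function on $\mathbb T_s$ is holomorphic in each angle and bounded by $C$, its Fourier coefficients are bounded by $Ce^{-s|k|}$. This follows by shifting the contours of the finitely many angles with $k_j\ne0$.

Choose $\sigma<\sigma_F/8$ so that $F(\mathbb T_{8\sigma})$ lies in the neighbourhood of Lemma 1. The perturbation $R_0=-i\epsilon(\partial F)K$ in (6) then satisfies $[\![R_0]\!]_{3\sigma}\le C\epsilon_*$. The Fourier coefficients of $1/(E_m-E_n)$ are at most $Ce^{-8\sigma|k|}$, uniformly in $m\ne n$. Entrywise division by $E_m-E_n$ is therefore bounded in $[\![\cdot]\!]_s$ for $s\le3\sigma$.

Next consider $B(\theta)=\mathrm{diag}\big(E_n(F(\theta))-E_n(0)\big)$. Its Fourier coefficients obey two bounds, one from (5) on the real torus and one from Lemma 1. Their geometric mean does not depend on the level:
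$$
|B_{nn,k}|\le\min\big(C/w_n,\ Cw_ne^{-8\sigma|k|}\big)\le Ce^{-4\sigma|k|}.
$$
Hence
$$
[\![B]\!]_{3\sigma}\le C. \tag{14}
$$

**Step 1: averaging.** Put $s_j=3\sigma-jL\epsilon_*$, with a constant $L$ chosen below. Suppose the generator is $D+Z_j+R_j$, where $Z_j$ is diagonal and
$$
[\![R_j]\!]_{s_j}\le2^{-j}[\![R_0]\!]_{3\sigma},\qquad [\![Z_j]\!]_{s_j}\le\sum_{i<j}[\![R_i]\!]_{s_i}\le C\epsilon_* .
$$
This is true for $j=0$, with $Z_0=0$.

Split $R_j$ into diagonal and off-diagonal parts. Solve $[D,Y_j]=-R_j^{\rm off}$ by entrywise division, so that $[\![Y_j]\!]_{s_j}\le C[\![R_j]\!]_{s_j}$. Equation (7), with $G=D+Z_j$, gives
$$
Z_{j+1}=Z_j+R_j^{\rm diag},\qquad R_{j+1}=[Z_j,Y_j]-i\epsilon\partial Y_j+Q .
$$
By (8),
$$
[\![R_{j+1}]\!]_{s_{j+1}}\le C(\epsilon_*+L^{-1})\,[\![R_j]\!]_{s_j}.
$$
The prefactor is at most $\frac12$ once $L$ is large and $\epsilon_*$ is small.

We stop after $\lfloor\sigma/(L\epsilon_*)\rfloor$ steps. The product $V_1=e^{Y_0}e^{Y_1}\cdots$ has then brought the generator to the form $D+Z+R$, with
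$$
[\![V_1-1]\!]_{2\sigma}+[\![Z]\!]_{2\sigma}\le C\epsilon_*,\qquad [\![R]\!]_{2\sigma}\le e^{-c_1/\epsilon_*}. \tag{15}
$$
The constant $c_1>0$ does not depend on $\epsilon_*$.

**Step 2: removal of the dynamical phases.** Let $g$ be the real diagonal solution of $\partial g=B+Z-\bar B-\bar Z$ with zero mean. By (12), (14) and (15), $[\![g]\!]_\sigma\le C$. The substitution $u=e^{-ig/\epsilon}u'$ turns the generator into
$$
\Lambda^{(0)}+R^{(0)},\qquad \Lambda^{(0)}=\bar D+\bar Z,\qquad R^{(0)}=e^{ig/\epsilon}R\,e^{-ig/\epsilon}.
$$

The factors $e^{\pm ig/\epsilon}$ can be exponentially large at complex angles, so we narrow the strip. For $\theta\in\mathbb T_{2\sigma_1}$ with $2\sigma_1\le\sigma$, convexity of the exponential gives
$$
|\mathrm{Im}\,g_{nn}(\theta)|\le\sum_k|g_{nn,k}|\big(e^{2\sigma_1|k|}-1\big)\le\frac{2\sigma_1}{\sigma}[\![g]\!]_\sigma .
$$
Fix $\sigma_1$, independent of $\epsilon_*$, so that the right side is at most $c_1/4$. On $\mathbb T_{2\sigma_1}$ the entries of $e^{\pm ig/\epsilon}$ are then bounded by $e^{c_1/4\epsilon_*}$. Their Lipschitz constants in $\epsilon$ are bounded by $C\epsilon_*^{-2}e^{c_1/4\epsilon_*}$. The Fourier bound gives $[\![e^{\pm ig/\epsilon}]\!]_{\sigma_1}\le C\epsilon_*^{-1}e^{c_1/4\epsilon_*}$. For small $\epsilon_*$ we conclude that
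$$
[\![\Lambda^{(0)}-\bar D]\!]_0\le C\epsilon_*,\qquad [\![R^{(0)}]\!]_{\sigma_1}\le\eta:=e^{-c_1/3\epsilon_*}. \tag{16}
$$

**Step 3: removal of the remainder.** Appendix B proves the following.

**Lemma 2.** *Assume (16). For $\epsilon\in[\epsilon_*,2\epsilon_*]$ outside a set of measure $C\eta^{1/4}$, there is a unitary $V_2(\theta)$ with $[\![V_2-1]\!]_{\sigma_1/2}\le C\eta^{1/2}$ that transforms $\Lambda^{(0)}+R^{(0)}$ into a constant real diagonal matrix $\Lambda$.*

Now put $V=V_1e^{-ig/\epsilon}V_2$. This gives (13). The middle factor commutes with $N$, so
$$
\|[N,V]\|\le[\![V_1-1]\!]+[\![V_2-1]\!]\le C\epsilon .
$$
Since $\Lambda$ also commutes with $N$, the operator
$$
I(t)=V(\epsilon\alpha t)\,N\,V(\epsilon\alpha t)^\dagger
$$
is an exact invariant, and $\|I(t)-N(t)\|\le C\epsilon$. This implies (2). Summing the excluded measures over dyadic intervals gives the bound on $\mathcal B$, and Theorem 1 is proved. $\square$

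The theorem has three direct consequences for $\epsilon\notin\mathcal B$.

First, let $P_n(t)$ project on the $n$th instantaneous level. Since $|N(t)-n|\ge1$ on all other levels,
$$
\sup_n\ \sup_{t,s}\ \big\|(1-P_n(t))\,U(t,s)\,P_n(s)\big\|\le C\epsilon .
$$
Every level is thus followed forever, with a common error bound.

Second, $\|N(t)\psi(t)\|\le\|N(0)\psi(0)\|+C\epsilon$ for normalized states. Because $H\le C(N+1)^{4/3}$, the energy stays bounded whenever $\psi(0)$ is in the domain of $N(0)$.

Third, let $b$ be the usual lowering matrix. Then $A(t)=Ve^{-i\Lambda t}b\,e^{i\Lambda t}V^\dagger$ solves the LvN equation, with $[A,A^\dagger]=1$ and $A^\dagger A=I(t)$. This is an exact counterpart of the Gaussian operators of [2]. Its number states remain $O(\epsilon)$-close to the instantaneous eigenstates, up to phases.

## 5. Resonant rates

We now show that $\mathcal B$ cannot be omitted, even for periodic forces and the two lowest levels. Fix $\sigma_F>0$, and let $\mathcal F$ be the Banach space of real $2\pi$-periodic functions with the norm in (11). For the force $F(\epsilon t)$ define
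$$
\mathcal D(F,\epsilon)=\sup_{t\ge0}\ \max_{n=0,1}\big\|(N(t)-n)\,U(t,0)\varphi_n(F(0))\big\| .
$$
This is the largest root-mean-square deviation of the quantum number. Theorem 1 gives $\mathcal D\le C\epsilon$ outside $\mathcal B$.

**Theorem 2.** *For every $F$ in a residual (Baire generic) subset of $\mathcal F$,*
$$
\limsup_{\epsilon\to0}\mathcal D(F,\epsilon)>0 .
$$

*Proof.* Fix integers $f_0$ and $l$, and a small $\tau>0$ depending only on $f_0,\omega,\lambda$. Let
$$
\mathcal G=\{F:\ \sup|F|\le f_0,\ \ \mathcal D(F,\epsilon)\le\tau\ \text{ for all }\epsilon\le1/l\}.
$$
By Duhamel's formula, the propagator over a finite time is strongly continuous in $F$ and $\epsilon$. Fatou's lemma, applied to $\sum_m(m-n)^2|u_m(t)|^2$, then shows that $\mathcal G$ is closed. It suffices to prove that $\mathcal G$ has empty interior, since there are countably many pairs $(f_0,l)$.

*Floquet states.* Let $F\in\mathcal G$, $\epsilon\le1/l$, $T=2\pi/\epsilon$ and $M=U(T,0)$. For $n=0,1$ and all $j\ge0$ we have $|\langle\varphi_n,M^j\varphi_n\rangle|^2\ge1-\tau^2$. By Wiener's theorem, the spectral measure of $M$ in $\varphi_n$ has an atom $z_n$ of mass at least $1-\tau^2$.

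Let $v_n$ be the projection of $\varphi_n$ on that eigenspace, and put $\psi_n(t)=U(t,0)v_n$. By the mean ergodic theorem, $\psi_n(t)$ is a limit of averages of $z_n^{-j}U(t+jT,0)\varphi_n$. Hence
$$
\|v_n-\varphi_n\|\le\tau,\qquad\|(N(t)-n)\psi_n(t)\|\le\tau .
$$

If $q_0$ is the node of $\varphi_1$, the integrand in $X_{10}=\int(q-q_0)\varphi_1\varphi_0\,dq$ has a fixed sign. Thus $|X_{10}|\ge c$. Since $q(N+1)^{-1}$ is bounded,
$$
\|q\psi_n(t)\|\le C,\qquad|\langle q\psi_1(t),\psi_0(t)\rangle|\ge c-C\tau . \tag{17}
$$

*A crossing.* The spectral measures are weakly continuous in $\epsilon$, and each has only one atom of mass above $\frac12$. So $z_n$ is continuous in $\epsilon$. By (10), $z_n=e^{-2\pi i\bar E_n/\epsilon}+O(\epsilon)$. Since $\bar E_1>\bar E_0$, the ratio $z_1/z_0$ winds around the circle infinitely often as $\epsilon\to0$. Fix an $\epsilon\le1/l$ at which $z_0=z_1=z$.

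*The crossing is unstable.* Suppose that $F$ is an interior point of $\mathcal G$. Let $h$ be a real trigonometric polynomial with $|h|\le1$. For small $\delta>0$ we have $F+\delta h\in\mathcal G$. Denote its quantities for $n=0$ by $z^\delta,v^\delta,\psi^\delta$. Duhamel's formula gives
$$
\sup_{0\le t\le T}\|\psi^\delta(t)-\psi_0(t)\|\le2\tau+o(1)\qquad(\delta\to0).
$$
Integrating the derivative of $\langle\psi_n,\psi^\delta\rangle$ over one period, we find
$$
(\bar z z^\delta-1)\langle v_n,v^\delta\rangle=i\delta\int_0^Th(\epsilon t)\,\langle q\psi_n,\psi^\delta\rangle\,dt,\qquad n=0,1 .
$$

For $n=0$ the overlap on the left has modulus at least $\frac12$, so $|\bar zz^\delta-1|\le C\delta T$. For $n=1$ it has modulus at most $C\tau$. Dividing the second identity by $\delta$ and letting $\delta\to0$ gives
$$
\Big|\int_0^Th(\epsilon t)\,\langle q\psi_1,\psi_0\rangle\,dt\Big|\le C\tau T .
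$$
Taking the supremum over $h$, we get $\int_0^T|\langle q\psi_1,\psi_0\rangle|\,dt\le C\tau T$. The constants depend only on $f_0,\omega,\lambda$, so this contradicts (17) when $\tau$ is small. $\square$

The same Fatou argument shows that the condition $\mathcal D>\tau$ is open in $\epsilon$. For a generic force, the breakdown therefore occurs on intervals of rates that accumulate at zero.

## 6. Discussions

We have determined in what sense the adiabaticity of the driven anharmonic oscillator is minimally broken. A single slow ramp leaves no excitation in the limit, at any coupling. Under a force that acts forever, the quantum number is a perpetual adiabatic invariant for most rates. For a generic periodic force it fails to be one at certain arbitrarily small rates. The breaking is of order one, and what is small is the set of rates at which it occurs. In terms of the time scale $\Delta=1/\epsilon$, Theorem 1 shows that the exceptional values in $(1/\epsilon_0,\infty)$ have finite total length.

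The anharmonicity enters through the widening gaps (3). They keep $K$ bounded, and they allow each Fourier mode of the drive to resonate with only finitely many pairs of levels. For this reason our constants are not uniform as $\lambda\to0$. We have not determined the best constant $c$ in the measure bound. A time-dependent frequency or coupling makes the analogue of $K$ unbounded, and is not covered by our proof.

## Appendix A. Spectral estimates

Write $H=p^2/2+W(q)$, and let $\langle\cdot\rangle$ denote the expectation in $\varphi=\varphi_n$, with energy $E=E_n$. The estimates below are uniform for $F$ in a compact interval. By the min–max principle, $E_n(F)\asymp w_n^4$ for large $n$.

*Moments.* The eigenvalue equation gives
$$
\tfrac12\|(q^j\varphi)'\|^2+\langle(W-E)q^{2j}\rangle=\tfrac12j^2\langle q^{2j-2}\rangle .
$$
Since $W-E\ge cq^4-Cw_n^4$, induction yields $\|q^j\varphi\|\le C_jw_n^j$ and $\|q^j\varphi'\|\le C_jw_n^{j+2}$. Higher derivatives are reduced to these by $\varphi''=2(W-E)\varphi$. Give $q$ weight 1 and $p$ weight 2. Every polynomial $P(q,p)$ of weight at most $s$ then satisfies
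$$
\|P\varphi_n\|\le C_Pw_n^s . \tag{18}
$$

*Proof of (5) and (3).* The density $\rho=\varphi^2$ obeys $\rho'''=8(W-E)\rho'+4W'\rho$. Integration by parts gives the hypervirial identity
$$
\langle\chi'''+8(E-W)\chi'-4W'\chi\rangle=0 \tag{19}
$$
for any smooth $\chi$ whose derivatives grow polynomially. We choose $\chi$ so that the quartic part of this expression equals $q$.

The function
$$
\Gamma(s)=\int_0^\infty\frac{dx}{s+\cosh x}
$$
is bounded with all its derivatives on $s\ge0$. It equals $\arccos s/\sqrt{1-s^2}$ for $s<1$, so by analyticity $(1-s^2)\Gamma'-s\Gamma=-1$ for all $s\ge0$. Hence $\xi(y)=-\Gamma(y^2)/16$ solves
$$
8(1-y^4)\xi'-16y^3\xi=y .
$$

For large $n$, put $\mu=\lambda/24$, $E=\mu\ell^4$ and $\chi(q)=\xi(q/\ell)/(\mu\ell^2)$. Then $\ell\asymp w_n$ and
$$
8(E-\mu q^4)\chi'-16\mu q^3\chi=q .
$$
The other terms in (19) come from $\chi'''$, from $Fq$ and from $\omega^2q^2/2$. By (18), their expectations are $O(\ell^{-5})$, $O(\ell^{-2})$ and $O(\ell^{-1})$, respectively. Thus $|X_{nn}|\le C/w_n$.

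Since $\partial_FE_n=-X_{nn}$, this proves (5). It follows that $E_{n+1}-E_n\ge cw_n$ for large $n$. For the remaining levels the same bound follows from simplicity and compactness. Summing the gaps gives (3).

*Proof of (4).* A commutator with $H$ raises the weight by at most one. By (18),
$$
|E_m-E_n|^j|X_{mn}|=|\langle\varphi_m,\mathrm{ad}_H^j(q)\varphi_n\rangle|\le C_jw_n^{j+1}.
$$
For $m>n$, combine this with (3). The case $m<n$ follows by symmetry, and $m=n$ follows from (18).

*Proof of Lemma 1.* First-order perturbation theory gives the closed equations of level dynamics (compare [18]),
$$
\partial_FE_n=-X_{nn},\qquad\partial_FX=[X,K], \tag{20}
$$
with $K$ defined by (6). Fix a real $F_1$, and put $e_n=E_n-E_n(F_1)$. Regard (20) as an equation for $(e,X)$ in the complex Banach space with norm
$$
\sup_n\frac{|e_n|}{w_n}+[\![\tilde X]\!],\qquad\tilde X_{mn}=\frac{X_{mn}}{w_{\max(m,n)}} .
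$$
By (4), the initial data are bounded uniformly in $F_1$.

As long as $\sup_n|e_n|/w_n$ is small, (3) persists with a smaller constant. Consequently
$$
\sum_j(1+|j|)^3\sup_{m-n=j}|K_{mn}|\le C[\![\tilde X]\!].
$$
We also have $w_{\max(m,l)}\le(1+|l-n|)^{1/3}w_{\max(m,n)}$. These two inequalities bound $XK$ and $KX$ in the norm used for $X$.

The vector field (20) is therefore holomorphic and bounded on a ball whose radius does not depend on $F_1$. Picard iteration gives a holomorphic solution on a disc about $F_1$ of uniform radius, with the bounds stated in the lemma. For real $F$, the true spectral data solve (20) and are Lipschitz in this norm by (3) and (4). They agree with this solution by uniqueness, and the local extensions patch together. $\square$

## Appendix B. Proof of Lemma 2

Put
$$
\gamma=\eta^{1/4},\qquad\delta_l=\frac{\sigma_1}{4(l+1)^2},\qquad s_l=\sigma_1-\sum_{i<l}\delta_i>\frac{\sigma_1}{2} .
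$$
Suppose that, on a closed set $O_l\subset[\epsilon_*,2\epsilon_*]$, the generator is $\Lambda^{(l)}+R^{(l)}$. Here $\Lambda^{(l)}$ is real, diagonal and independent of $\theta$, and
$$
[\![\Lambda^{(l)}-\bar D]\!]_0\le C\epsilon_* . \tag{21}
$$
Write $\eta_l=[\![R^{(l)}]\!]_{s_l}$, with all norms taken over the current set of rates. By (21), the entries $\Lambda_n^{(l)}$ have uniformly bounded Lipschitz constants in $\epsilon$. They also satisfy (3) with a smaller $c$.

Let $O_{l+1}$ be the subset of $O_l$ on which
$$
|d_{kmn}|\ge\gamma\,2^{-l}e^{-2|k|^a},\qquad d_{kmn}=\epsilon\,\alpha\cdot k+\Lambda^{(l)}_m-\Lambda^{(l)}_n, \tag{22}
$$
whenever $k\ne0$ or $m\ne n$. For these indices define $Y_{mn,k}=-R^{(l)}_{mn,k}/d_{kmn}$, and put $Y_{nn,0}=0$. This $Y=Y_l$ is anti-Hermitian.

In (7) we then have $S=\bar R^{(l),\rm diag}-R^{(l)}$. The new generator is given by
$$
\Lambda^{(l+1)}=\Lambda^{(l)}+\bar R^{(l),\rm diag},\qquad R^{(l+1)}=Q .
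$$

*Convergence.* The Lipschitz constant of $d_{kmn}$ is at most $C(1+|k|)$. Therefore
$$
\sup|d_{kmn}^{-1}|+\epsilon_*\,\mathrm{Lip}\,d_{kmn}^{-1}\le C\gamma^{-2}4^l(1+|k|)\,e^{4|k|^a}.
$$
For $0<\delta\le1$ we have $\sup_{x\ge0}(1+x)e^{4x^a-\delta x}\le\exp(C\delta^{-a/(1-a)})$. Put $x_l=\gamma^{-2}\eta_l$ and $\mu_l=\exp\big(C(l+1)^{2a/(1-a)}\big)$. Using (8), we obtain
$$
[\![Y_l]\!]_{s_{l+1}}\le\mu_lx_l,\qquad x_{l+1}\le\mu_lx_l^2,
$$
provided that $\mu_lx_l\le1$.

The sum $\Sigma=\sum_l2^{-l-1}\log\mu_l$ is finite, and $x_0\le\eta^{1/2}$. Iterating the last inequality gives
$$
\mu_lx_l\le\big(e^{2\Sigma}\eta^{1/2}\big)^{2^l}.
$$
For small $\epsilon_*$, this verifies the proviso and yields $\sum_l\big([\![Y_l]\!]_{s_{l+1}}+\eta_l\big)\le C\eta^{1/2}$. In particular (21) holds at every step with a common constant.

On $\bigcap_lO_l$, the product $V_2=e^{Y_0}e^{Y_1}\cdots$ converges with the stated bound, and $\Lambda^{(l)}$ converges to a matrix $\Lambda$. By Duhamel's formula, the propagator of $\Lambda^{(l)}+R^{(l)}$ differs from $e^{-i\Lambda(t-s)}$ by at most $|t-s|\big(\eta_l+\|\Lambda^{(l)}-\Lambda\|\big)$. This tends to zero, so $V_2$ performs the required reduction.

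*The excluded rates.* For $k=0$, condition (22) follows from the gaps. For $m=n$, it follows from (12), because $\gamma\le\kappa\epsilon_*$.

Suppose it fails at some rate, with $k\ne0$ and $m\ne n$. Then
$$
|\epsilon\,\alpha\cdot k|\ge c\,w_{\max(m,n)} .
$$
This has two consequences. First, $m,n\le C|k|^3$, so at most $C|k|^6$ pairs occur for each $k$. Second, $|\alpha\cdot k|\ge c/\epsilon_*$, which exceeds the Lipschitz constant of $\Lambda^{(l)}_m-\Lambda^{(l)}_n$ by at least one.

Hence $|d_{kmn}(\epsilon)-d_{kmn}(\epsilon')|\ge|\epsilon-\epsilon'|$ on $O_l$. The rates that violate (22) for this triple therefore lie in an interval of length $2\gamma\,2^{-l}e^{-2|k|^a}$. The total excluded measure is at most
$$
C\gamma\sum_l2^{-l}\sum_k|k|^6e^{-2|k|^a}\le C\gamma=C\eta^{1/4}. \qquad\square
$$
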